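\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{\mathbf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\IO}{I\Omega}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\grDR}{\mathrm{gr}^F_{-p}\mathrm{DR}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title[Macdonald polynomials and quasimaps]{Macdonald polynomials and quasimap spaces for arbitrary simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 33D52; Secondary 14D24, 14M15, 32S35}
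\keywords{Macdonald polynomials, quasimaps, zastava spaces, Hodge modules, duality, recurrence relations}

\begin{abstract}
We realize the Macdonald polynomials of every reduced root system as limits of equivariant Euler characteristics on Drinfeld's spaces of quasimaps, with Saito's intersection complexes in the role of differential forms. Braverman, Finkelberg and Shiraishi obtained such a formula in type $A$ and left the other types open. We derive it from difference equations for the local Euler characteristics. These also lead to recurrence relations and to a duality that exchanges the root system with its dual.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $G$ be a simple, simply connected complex group with flag variety $\cB$. The maps $\PP^1\to\cB$ of degree $\alpha$ have a compactification $\cQ^\alpha$, due to Drinfeld, whose points are called quasimaps. Equivariant integrals on these spaces produce eigenfunctions of quantum integrable systems. The structure sheaf gives the $q$-Toda lattice, as was shown by Givental and Lee for $SL_N$ \cite{GL} and by Braverman and Finkelberg for simply laced groups \cite{BF}. For $SL_N$ one can go further, because $\cQ^\alpha$ has a small resolution, the Laumon space \cite{Ku}. Negu\c{t} obtained the Calogero-Sutherland system from its tangent bundle \cite{Ne}. Braverman, Finkelberg and Shiraishi then proved that the Euler characteristics of its sheaves of differential forms, twisted by a line bundle, converge to explicit multiples of the Macdonald polynomials \cite{BFS}.

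For other groups no such resolution is available. The problem of finding the same formula for every $G$ was posed in Ref.~\cite{BFS}, with the conjecture that perverse coherent sheaves \cite{AB} should replace the direct images from the Laumon space. As far as we know, the later work on this construction has stayed within finite and affine type $A$ (see e.g.\ \cite{Sh}).

Here we solve the problem for all $G$, simply laced or not. The replacements are the graded pieces $\IO^p$ of the de Rham complex of the intersection cohomology Hodge module of $\cQ^\alpha$. We prove (Theorem~\ref{main}) that
\[
\lim_{\alpha\to\infty}\sum_p(-t)^p\chi\bigl(\cQ^\alpha,\IO^p\otimes\cO(\lambda)\bigr)
\]
is an explicit multiple of the Macdonald polynomial $P_\lambda$ if $\lambda$ is dominant, and is zero otherwise. For $SL_N$ this is the theorem of Ref.~\cite{BFS}. We also verify that the complexes $\IO^p$ satisfy the expected perversity conditions (Theorem~\ref{perv}). Our statements concern the finite-dimensional spaces $\cQ^\alpha$, as does the type $A$ theorem. The conjecture in Ref.~\cite{BFS} is phrased on a scheme of formal arcs, and we do not prove it in that form (see Section~\ref{arcs}).

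The plan resembles, and the proof of Theorem~\ref{rec} draws on, van Diejen's treatment of the Koornwinder-Macdonald polynomials \cite{vD}, which extends an argument of Koornwinder in type $A$ \cite[Ch.~VI]{Ma1}. There a full family of commuting difference operators is converted, by an exchange of variable and degree, into recurrence relations, and these determine the normalization. In our setting the degree of a quasimap plays the part of the shift in a difference operator. Macdonald's difference equations thereby become recurrences for the local Euler characteristics, and the recurrences control the limit of large degree. We borrow three further tools: Givental's recursion along multiply covered lines \cite{Gi}, the residue conditions of Ginzburg, Kapranov and Vasserot \cite{GKV}, and a uniqueness argument of the kind used by Chalykh for Baker-Akhiezer functions \cite{Cha}.

\section{Macdonald polynomials}\label{sec2}

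Let $T\subset G$ be a maximal torus, $R$ the root system and $W$ the Weyl group. We write $P$, $Q$ and $Q^\vee$ for the weight, root and coroot lattices, $a_i$ for the simple roots and $\omega_i$ for the fundamental weights. The cones spanned by the positive roots and coroots are $Q_+$ and $Q^\vee_+$. With $\rho$ and $\rho^\vee$ the usual half sums, put
\[
|\beta|=\langle\beta,\rho\rangle,\qquad \hgt\mu=\langle\rho^\vee,\mu\rangle,\qquad h_a=|a^\vee|,\qquad \lambda_a=\langle a^\vee,\lambda\rangle .
\]
A bar denotes the involution $e^\mu\mapsto e^{-\mu}$. For $\nu\in Q^\vee$ we set $T_\nu e^\mu=q^{\langle\nu,\mu\rangle}e^\mu$. We shall use the products
\[
\Delta_+=\prod_{a>0}\frac{(e^a;q)_\infty}{(te^a;q)_\infty},\qquad
\Gamma_0=\prod_{a>0}\frac{1-te^{-a}}{1-e^{-a}},\qquad
\Gamma_1=\prod_{a>0}\frac{(qte^{-a};q)_\infty}{(qe^{-a};q)_\infty},
\]
together with $\Gamma=\Gamma_0\Gamma_1$ and the weight function $\Delta=\Delta_+\overline{\Delta_+}=\Delta_+/\Gamma$.

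For dominant $\lambda\in P$ let $m_\lambda$ be the orbit sum of $e^\lambda$. The Macdonald polynomial $P_\lambda$ is determined by
\begin{itemize}
\item[i.] $P_\lambda=m_\lambda+\sum_{\mu<\lambda}c_{\lambda\mu}m_\mu$;
\item[ii.] $\langle P_\lambda,m_\mu\rangle=0$ for $\mu<\lambda$,
\end{itemize}
where $\langle g,h\rangle=|W|^{-1}\CT(g\bar h\Delta)$ and $\CT$ is the constant term. The coefficients $c_{\lambda\mu}\in\Q(q,t)$ are regular at $q=t=0$. The following results are due to Macdonald and Cherednik \cite{Ch1,Ch2,Ma2}.

{\em Difference equations.} For each $W$-invariant Laurent polynomial $f=\sum_{\nu\in Q^\vee}f_\nu X^\nu$ with rational coefficients there is a $W$-invariant operator $D_f=\sum_\nu A_{f,\nu}T_\nu$ such that
\begin{equation}\label{eig}
D_fP_\lambda=f(q^\lambda t^\rho)P_\lambda .
\end{equation}
Here $X=q^\lambda t^\rho$ means $X^\nu=q^{\langle\nu,\lambda\rangle}t^{|\nu|}$, and $\nu$ runs over the points of $Q^\vee$ in the convex hull of the support of $f$. Each $A_{f,\nu}$ is a Laurent polynomial in $q$, $t$ and the $e^{a}$, divided by a product of factors $1-q^ne^a$. It can be expanded as a power series in the $e^{-a_i}$, with constant term $f_\nu t^{|\nu|}$, and as a power series in the $e^{a_i}$, with constant term $f_\nu t^{-|\nu|}$.

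{\em Symmetry.} Let $\bar f(X)=f(X^{-1})$. The operator $D_{\bar f}$ is the conjugate of $D_f$ by the bar involution, and it is also the formal transpose of $D_f$ with respect to $\Delta$:
\begin{equation}\label{sym}
A_{\bar f,-\nu}=\overline{A_{f,\nu}},\qquad A_{f,\nu}\,\Delta=T_\nu(A_{\bar f,-\nu}\,\Delta).
\end{equation}

{\em Duality.} Mark the objects attached to the dual root system by an asterisk, and put $\tilde P_\lambda=P_\lambda/P_\lambda(t^{\rho^\vee})$. For dominant $\lambda\in P$ and $\mu\in Q^\vee$,
\begin{equation}\label{dual}
\tilde P_\lambda(q^\mu t^{\rho^\vee})=\tilde P^*_\mu(q^\lambda t^\rho),\qquad
P_\lambda(t^{\rho^\vee})=t^{-\hgt\lambda}\prod_{a>0}\frac{(t^{h_a+1};q)_{\lambda_a}}{(t^{h_a};q)_{\lambda_a}} .
\end{equation}

{\em Orthogonality.}
\begin{equation}\label{norm}
\langle P_\lambda,P_\mu\rangle=\delta_{\lambda\mu}\prod_{a>0}
\frac{(q^{\lambda_a}t^{h_a},\,q^{\lambda_a+1}t^{h_a};q)_\infty}{(q^{\lambda_a}t^{h_a+1},\,q^{\lambda_a+1}t^{h_a-1};q)_\infty}.
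\end{equation}

We shall need the coefficients of $\Gamma^{-1}D_f\Gamma$. By Eq.~\eqref{sym} they are
\begin{equation}\label{At}
\tilde A_\nu=A_{f,\nu}\,\frac{T_\nu\Gamma}{\Gamma}=\frac{T_\nu(A_{\bar f,-\nu}\,\Delta_+)}{\Delta_+}.
\end{equation}

\begin{lem}\label{coef}
The denominator of $\tilde A_\nu$ is a product of factors $1-q^ne^a$. Moreover, $\tilde A_\nu$ can be expanded as a power series in the $e^{-a_i}$ and as a power series in the $e^{a_i}$, and both have constant term $f_\nu t^{|\nu|}$.
\end{lem}

\begin{proof}
In the first expression in Eq.~\eqref{At}, the denominators involving $t$ are of the form $1-tq^ne^{-a}$ with $a>0$. In the second they are of the form $1-tq^ne^{a}$ with $a>0$. So none of them survives. The constant terms of $T_\nu\Gamma/\Gamma$ in the two expansions are $1$ and $t^{2|\nu|}$, which gives the second statement.
\end{proof}

\section{Quasimap spaces}\label{sec3}

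Let $V_i$ be the irreducible $G$-module with highest weight $\omega_i$ and highest weight vector $v_i$. Let $v_i^*\in V_i^*$ be the lowest weight vector with $\langle v_i^*,v_i\rangle=1$. Then $\cB$ is the orbit of $([v_i^*])_i$ in $\prod_i\PP(V_i^*)$. The unipotent group $N$ that fixes all $v_i$ acts simply transitively on the big cell.

A map $\PP^1\to\cB$ of degree $\alpha\in Q^\vee_+$ is given by polynomials $\phi_i(s)\in V_i^*[s]$ of degree at most $\langle\alpha,\omega_i\rangle$, each up to a scalar. The variety $\cQ^\alpha$ is the closure of the set of such maps in the resulting product of projective spaces. It is irreducible of dimension $2|\alpha|+\dim\cB$. A point of it consists of a {\em defect} $\sum_j\beta_j\cdot s_j$, with $\beta_j\in Q^\vee_+$ and $s_j\in\PP^1$, and a map of degree $\alpha-\sum_j\beta_j$. The hyperplane bundles $\cO(\omega_i)$ generate line bundles $\cO(\lambda)$, $\lambda\in P$. We let $\bT=\C^*\times T$ act so that the coefficient of $s^n$ in $\langle\phi_i,v\rangle$ has character $q^ne^\mu$ when $v$ has weight $\mu$.

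The {\em zastava space} $Z^\alpha\subset\cQ^\alpha$ is defined by $\phi_i(0)=v_i^*$. It is an irreducible affine variety of dimension $2|\alpha|$, and its coordinates have characters $q^ne^{-\mu}$ with $n\geq1$ and $\mu\in Q_+$. The polynomials $\langle\phi_i,v_i\rangle$ define a map $\pi$ from $Z^\alpha$ to the space $\A^\alpha$ of divisors of degree $\alpha$ on $\PP^1\setminus\{0\}$. The constant maps with defect form a section $\iota$ of $\pi$. We use the following facts from Refs.~\cite{FM,FFKM,BFGM}.

{\em Factorization.} The open part of $\cQ^\alpha$ on which no $\langle\phi_i,v_i\rangle$ vanishes identically is an $N$-torsor over a variety $\cZ^\alpha\supset Z^\alpha$, and $\pi$ extends to a map from $\cZ^\alpha$ to the divisors on $\PP^1$. Over pairs of disjoint divisors there is a canonical \'etale map $\cZ^\beta\times\cZ^\gamma\to\cZ^{\beta+\gamma}$ that covers the addition of divisors, and is bijective on fibres. The points without defect in a fibre of $\pi$ form a variety of dimension $|\alpha|$.

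{\em Stalks.} Let $\kappa=(n_a)_{a>0}$ run over the decompositions $\alpha=\sum n_aa^\vee$. Put $\#\kappa=\sum n_a$ and $\A^\kappa=\prod_a\mathrm{Sym}^{n_a}(\PP^1\setminus\{0\})$, and let $i_\kappa:\A^\kappa\to\A^\alpha$ be the natural finite map. The intersection complex of $Z^\alpha$ satisfies
\begin{equation}\label{stalk}
\iota^*\IC\cong\bigoplus_\kappa i_{\kappa*}\Q[2\#\kappa].
\end{equation}

For an irreducible variety $M$ of dimension $d$, regard $\IC$ as a pure Hodge module and put
\[
\IO^p=\grDR(\IC)[p-d].
\]
We need these results of Saito \cite{Sa1,Sa2} (see also Ref.~\cite{KS}).
\begin{itemize}
\item[a.] $\IO^p$ is a bounded complex with coherent cohomology, and is zero unless $0\leq p\leq d$. It equals $\Omega^p$ on the smooth locus, commutes with \'etale pullback, and satisfies the K\"unneth formula.
\item[b.] The Grothendieck dual of $\IO^p$ is $\IO^{d-p}[d]$.
\item[c.] The functor $\grDR$ is triangulated on the derived category of mixed Hodge modules and commutes with proper direct images. If $M$ is smooth and $j$ is the inclusion of the complement of a normal crossings divisor $Y$, it sends $j_!\Q[d]$ to $\Omega^p(\log Y)(-Y)[d-p]$.
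\item[d.] If $r$ is a projective resolution of $M$, then $\IC$ is a direct summand of $r_*\Q[d]$. Equality holds if $r$ is small.
\end{itemize}
When a torus acts, an equivariant embedding in a smooth variety makes $\IO^p$ a complex of equivariant sheaves. The isomorphisms above are natural with respect to automorphisms, and in (d) the summand is a canonical subquotient (the part of $H^0$ with full support). Hence they may be used to compare weights on cohomology.

We define
\begin{align*}
\chi_\alpha(\lambda)&=\sum_{k,p}(-1)^k(-t)^p\ch H^k\bigl(\cQ^\alpha,\IO^p\otimes\cO(\lambda)\bigr),\\
J_\alpha&=\sum_{k,p}(-1)^k(-t)^p\ch H^k(Z^\alpha,\IO^p),\qquad J(x)=\sum_{\alpha\in Q_+^\vee}x^\alpha J_\alpha .
\end{align*}
Thus $\chi_\alpha(\lambda)$ is a $W$-invariant Laurent polynomial, and $J_\alpha$ is a rational function whose denominator is a product of factors $1-q^ne^{-\mu}$ with $n\geq 1$, $\mu\in Q_+$. Let $\tau$ be the substitution $q\mapsto q^{-1}$ and put $\check J_\alpha=\tau J_\alpha$. We set $J_\alpha=0$ for $\alpha\notin Q_+^\vee$.

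The next lemma is a weight estimate of the kind used by Teleman \cite{Te}.

\begin{lem}\label{weights}
Let $\sigma$ be a cocharacter of $\bT$ with nonnegative weights on $\C[Z^\alpha]$. Let $Z_0$ be its fixed locus and $j$ the inclusion of $Z^\alpha\setminus Z_0$. Then the weights of $\sigma$ are nonnegative on $H^*(Z^\alpha,\IO^p)$, positive on $H^*(Z^\alpha,\grDR(j_!j^*\IC))$, and nonpositive on $H^*_{Z_0}(Z^\alpha,\IO^p)$.
\end{lem}

\begin{proof}
We may assume $Z_0\neq Z^\alpha$. Choose an equivariant projective resolution $\tilde Z$ on which the functions of positive weight generate the ideal of a divisor with simple normal crossings support $Y$. By (c) and (d) it suffices to treat $H^*(\tilde Z,\Omega^p)$, $H^*(\tilde Z,\Omega^p(\log Y)(-Y))$ and $H_Y^*(\tilde Z,\Omega^p)$.

Every point of $\tilde Z$ has a limit under $\sigma$, so $\tilde Z$ is filtered by the attracting sets of its fixed components $F$. Let $\mathcal N$ be the normal bundle of such a set along $F$. The local cohomology of a vector bundle $\mathcal E$ along this set has a filtration whose pieces are the cohomology of $\mathcal E|_F\otimes\det\mathcal N$ tensored with bundles of nonnegative weights. At a point of $F$ choose coordinates $u_i$ of weights $m_i$ such that $Y=\{\prod_{i\in I}u_i=0\}$. The weight of $\det\mathcal N$ is $\sum_{m_i<0}|m_i|$, and the weights of $\Omega^p$ are sums $\sum_{i\in L}m_i$ over subsets $L$. This proves the first claim. For $\Omega^p(\log Y)(-Y)$ only subsets $L\supset I$ occur. Some $m_i$ with $i\in I$ is positive, because the ideal is locally generated by a monomial of positive weight. This proves the second claim. Finally, $Y$ is the union of the attracting sets for $\sigma^{-1}$, and the same count gives the third.
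\end{proof}

\begin{lem}\label{Jprop}
One has $J_\alpha\in\Z[t][e^{-a_i}][[q]]$ and
\begin{equation}\label{serre}
\check J_\alpha=t^{2|\alpha|}\,\overline{J_\alpha}\big|_{t\mapsto1/t}\in\Z[t][e^{a_i}][[q]].
\end{equation}
The constant terms of $J(x)$ at $e^{-a_i}=0$ and of $\check J(x)$ at $e^{a_i}=0$ are, respectively,
\begin{equation}\label{E}
E(x)=\prod_{a>0}\frac{(qt^{h_a}x^{a^\vee};q)_\infty}{(t^{h_a-1}x^{a^\vee};q)_\infty},\qquad
E'(x)=\prod_{a>0}\frac{(qt^{h_a}x^{a^\vee};q)_\infty}{(t^{h_a+1}x^{a^\vee};q)_\infty}.
\end{equation}
\end{lem}

\begin{proof}
The first statement is Lemma~\ref{weights} for the factor $\C^*$ of $\bT$ and for the antidominant cocharacters of $T$. Grothendieck duality inverts $q$ and the $e^\mu$ in the character of a complex, regarded as a rational function. (This is checked on a finite free resolution over the ambient polynomial ring.) So (b) gives Eq.~\eqref{serre}.

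Now take $\sigma=-2\rho^\vee$, so that $Z_0=\iota(\A^\alpha)$. By Lemma~\ref{weights} and the triangle $j_!j^*\IC\to\IC\to\iota_*\iota^*\IC$, the part of $H^*(Z^\alpha,\IO^p)$ of weight zero is computed by $\iota^*\IC$. This complex is pure, since the contraction identifies it with $\pi_*\IC$. The maps $i_\kappa$ are birational onto distinct images, so each summand in Eq.~\eqref{stalk} has its own support and is generically constant of rank one. It is therefore of Tate type, and purity forces the twist $(\#\kappa-|\alpha|)$. It follows that
\begin{equation}\label{wzero}
H^k(Z^\alpha,\IO^p)^\sigma\cong\bigoplus_{\#\kappa=|\alpha|-k}H^0(\A^\kappa,\Omega^{p-k}).
\end{equation}
The coordinates on $\mathrm{Sym}^n$ have characters $q,\ldots,q^n$. So the constant term of $J(x)$ is
\[
\prod_{a>0}\sum_{n\geq0}\frac{(qt;q)_n}{(q;q)_n}\bigl(t^{h_a-1}x^{a^\vee}\bigr)^n,
\]
which is $E(x)$ by the $q$-binomial theorem. The formula for $E'$ follows from Eq.~\eqref{serre}.
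\end{proof}

The $\bT$-fixed points of $\cQ^\alpha$ are the $W$-translates of the constant maps $([v_i^*])_i$ with defect $\beta\cdot0+\gamma\cdot\infty$, where $\beta+\gamma=\alpha$. At such a map the fibre of $\cO(\lambda)$ has character $q^{\langle\beta,\lambda\rangle}e^\lambda$. By factorization, an invariant affine neighbourhood of the origin in $N\times Z^\beta\times Z^\gamma$ is an equivariant \'etale neighbourhood of this point, with $q$ inverted on $Z^\beta$. (An $N$-torsor over an affine $\bT$-variety is equivariantly trivial.) The Lefschetz formula for singular varieties \cite{BFQ,Th} and (a) now give, as in Refs.~\cite{BF,BFS}:

{\em Fixed point formula}
\begin{equation}\label{fix}
\chi_\alpha(\lambda)=\sum_{w\in W}w\Bigl(e^\lambda\,\Gamma_0\sum_{\beta+\gamma=\alpha}q^{\langle\beta,\lambda\rangle}\check J_\beta J_\gamma\Bigr).
\end{equation}

{\em Remark:} For $SL_N$, (c) and (d) show that $\IO^p$ is the direct image of $\Omega^p$ from the Laumon space. So $\chi_\alpha(\lambda)$ and $J_\alpha$ are then the quantities studied in Ref.~\cite{BFS}.

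\section{Difference equations, recurrence relations and duality}\label{sec4}

In Eq.~\eqref{fix} the variable $x$ that counts the degree is evaluated at $q^\lambda$. The following theorem says that it is the spectral variable of the Macdonald operators.

\begin{thm}[difference equations]\label{diff}
For every $f$ one has
\begin{equation}\label{diffeq}
\sum_\nu x^\nu\tilde A_\nu\,T_\nu\check J(x)=f(t^\rho x)\,\check J(x).
\end{equation}
Equivalently, $\Gamma\check J(x)$ satisfies the same equation with $A_{f,\nu}$ in place of $\tilde A_\nu$.
\end{thm}

The proof is given in Section~\ref{sec6}. We first draw the consequences. Put $X^\beta=t^{|\beta|}x^\beta$, and let $y^\mu$ $(\mu\in Q_+)$ be a second set of variables. All our equations will have the form
\begin{equation}\label{gen}
\sum_\nu X^\nu B_\nu(y)\,S(X,q^{\epsilon\nu}y)=f(X)\,S(X,y),
\end{equation}
where $\epsilon=\pm1$, the shift multiplies $y^\mu$ by $q^{\epsilon\langle\nu,\mu\rangle}$, and $B_\nu(0)=f_\nu$. Moreover, $t^mB_\nu\in\Q(q)[t][[y]]$ for some $m\geq0$.

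\begin{lem}\label{formal}
Let $f$ be the orbit sum of $X^{2\rho^\vee}$. A solution $S=\sum_\mu S^\mu(X)y^\mu$ of Eq.~\eqref{gen} is determined by $S^0$. The same holds for the equation specialized at $X=q^\lambda t^\rho$, $\lambda\in P$. If $S^0=1$, then $S^\mu$ is a rational function of $X$ that is regular at all these points, and $t^{m\hgt\mu}S^\mu\in\Q(q)[t][[X]]$.
\end{lem}

\begin{proof}
Write $B_\nu=\sum_\delta B_{\nu,\delta}y^\delta$. The coefficient of $y^\mu$ in Eq.~\eqref{gen} reads
\[
\bigl(f(X)-f(q^{\epsilon\mu}X)\bigr)S^\mu=\sum_\nu\sum_{0<\delta\leq\mu}X^\nu B_{\nu,\delta}\,q^{\epsilon\langle\nu,\mu-\delta\rangle}S^{\mu-\delta}.
\]
After multiplication by $X^{2\rho^\vee}$ all exponents of $X$ lie in $Q_+^\vee$. For $\mu\neq0$ the factor on the left then has constant term $1-q^{-2\epsilon\hgt\mu}\neq0$. So it is a unit in $\Q(q)[[X]]$, and it does not vanish at $X=q^\lambda t^\rho$. All claims follow by induction on $\hgt\mu$.
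\end{proof}

For the rest of this section let $y^\mu=e^{-\mu}$, and define
\[
K(X,y)=\prod_{a>0}\frac{(tX^{a^\vee};q)_\infty}{(qt^{-1}X^{a^\vee};q)_\infty}\;\Gamma\,\check J(x)\in\Q(q,t)[[X,y]].
\]
On formal series one has $(u;q^{-1})_\infty=1/(qu;q)_\infty$. Hence Lemma~\ref{Jprop} gives
\begin{equation}\label{bdry}
K(0,y)=\prod_{a>0}\frac{(ty^a;q)_\infty}{(y^a;q)_\infty},\qquad
K(X,0)=\prod_{a>0}\frac{(tX^{a^\vee};q)_\infty}{(X^{a^\vee};q)_\infty}.
\end{equation}

\begin{thm}[recurrence relations]\label{rec}
For every $g\in\Q[Q]^W$ one has
\begin{equation}\label{receq}
g(y^{-1})\,K(X,y)=\sum_{\nu\in Q}t^{\hgt\nu}y^{-\nu}A^*_{g,\nu}(X)\,K(q^\nu X,y).
\end{equation}
\end{thm}

\begin{proof}
We argue as in Ref.~\cite[Sec.~4]{vD}. Let $\lambda$ be so dominant that all the weights $\lambda+\nu$ below are dominant. Evaluate the equation $D_g^*\tilde P^*_\mu=g(q^\mu t^{\rho^\vee})\tilde P_\mu^*$ at $q^\lambda t^\rho$ and apply the Duality \eqref{dual}. This shows that
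\begin{equation}\label{pieri}
g\,\tilde P_\lambda=\sum_\nu A^*_{g,\nu}(q^\lambda t^\rho)\,\tilde P_{\lambda+\nu}
\end{equation}
at all points $q^\mu t^{\rho^\vee}$, and hence identically.

Put $\Phi=K(X,y)/K(X,0)$. By Theorem~\ref{diff} it solves Eq.~\eqref{gen} with $\epsilon=-1$ and $B_\nu=t^{-|\nu|}A_{f,\nu}$. So its coefficients are rational in $X$, and Eq.~\eqref{eig} and Lemma~\ref{formal} give $P_\lambda=e^\lambda\Phi(q^\lambda t^\rho,y)$. By Eqs.~\eqref{dual} and \eqref{bdry}, $P_\lambda(t^{\rho^\vee})/P_{\lambda+\nu}(t^{\rho^\vee})$ is the value at $X=q^\lambda t^\rho$ of the rational function $t^{\hgt\nu}K(q^\nu X,0)/K(X,0)$. Thus Eq.~\eqref{pieri} is Eq.~\eqref{receq}, divided by $K(X,0)$ and evaluated at $X=q^\lambda t^\rho$. For each power of $y$ this is an identity between rational functions of $X$, and these points are Zariski dense.
\end{proof}

The coefficient of $X^\alpha$ in Eq.~\eqref{receq} expresses $\check J_\alpha$ in terms of the $\check J_\beta$ with $\beta<\alpha$.

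\begin{thm}[duality]\label{dthm}
Let $K^*$ be the series attached to the simply connected group with root system $R^\vee$. Then $K(X,y)=K^*(y,X)$. Equivalently, passing to the dual root system interchanges $X$ and $y$ in
\[
\prod_{a>0}(t^{-1}X^{a^\vee},\,qy^a;q)_\infty\;J(x).
\]
\end{thm}

\begin{proof}
Write Theorem~\ref{diff} for $R^\vee$, replace $(g,\nu)$ by $(\bar g,-\nu)$, and use the first relation in Eq.~\eqref{sym}. The result is Eq.~\eqref{receq} for $K^*(y,X)$. By Lemma~\ref{formal} for $R^\vee$, a solution is determined by its restriction to $X=0$, and the two restrictions agree by Eq.~\eqref{bdry}. The displayed series is obtained by applying $\tau$ to $K/\prod_{a>0}(tX^{a^\vee},ty^a;q)_\infty$.
\end{proof}

{\em Remark:} The series $\Phi$ is the Harish-Chandra series of the Macdonald operators, and its bispectral duality is known \cite{NS,St}. What is new outside type $A$ is that the zastava spaces compute it.

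\section{Normalization and the limit of large degree}\label{sec5}

For an integer $k\geq1$ let $v$ be the monomial valuation with $v(q)=1$, $v(t)=k$ and $v(e^\mu)=0$. Let $\mathcal R$ be the completion of $\Q[P][q^{\pm1},t^{\pm1}]$ with respect to $v$; it is a domain. We write $\alpha\to\infty$ when all $\langle\alpha,\omega_i\rangle$ tend to infinity. Put
\[
S=J(x)/E(x)=\sum_\beta x^\beta S_\beta,\qquad S'=\check J(x)/E'(x)=\sum_\beta x^\beta S'_\beta .
\]
By Theorem~\ref{diff} and Lemma~\ref{coef}, both series satisfy Eq.~\eqref{gen} with $\epsilon=1$, for every $f$. For $S'$ we take $y^\mu=e^\mu$ and $B_\nu=t^{-|\nu|}\tilde A_\nu$. For $S$ we take $y^\mu=e^{-\mu}$ and
\begin{equation}\label{BS}
B_\nu=t^{-|\nu|}\,\tau\tilde A_\nu=t^{-|\nu|}\,\tau(A_{f,\nu})\,\Gamma_1/T_{-\nu}\Gamma_1 .
\end{equation}
In both cases the series equals $1$ at $y=0$, and its coefficients lie in $\Z[t][y][[q]]$.

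\begin{lem}\label{growth}
The numbers $v(S_\beta)-k|\beta|$ and $v(\check J_\beta)-k|\beta|$ are bounded below.
\end{lem}

\begin{proof}
The coefficient of $x^\beta$ in $E'$ is divisible by $t^{|\beta|}$, so it suffices to treat $S$ and $S'$. The argument is the same for both. For $\xi\in Q^\vee$ let $v_\xi$ be the monomial valuation on rational functions with $v_\xi(q)=1$, $v_\xi(t)=k$ and $v_\xi(y^\mu)=\langle\xi,\mu\rangle$. Call $\xi$ {\em good} if $v_\xi(S_\beta)-k|\beta|$ is bounded below. We show that every $\xi$ is good; the lemma is the case $\xi=0$.

By Lemma~\ref{formal}, every monomial $q^nt^py^\mu$ in the expansion of $S_\beta$ has $p+m\hgt\mu\geq|\beta|$, and we know that $n\geq0$. For dominant $\xi$ this expansion converges with respect to $v_\xi$. Hence $\xi$ is good if all $\langle\xi,a_i\rangle\geq km$.

Let $\varpi_i\in Q^\vee$ be a positive multiple of the $i$-th fundamental coweight. Let $\Pi_i$ be the set of points of $Q^\vee$ in the convex hull of $W\varpi_i$; it contains $0$. For the orbit sum $f$ of $X^{\varpi_i}$, Eq.~\eqref{gen} is the recurrence
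\[
\sum_{\nu\in\Pi_i}t^{|\nu|}B_\nu(y)\,S_{\beta-\nu}(q^\nu y)=\sum_{\nu\in\Pi_i}f_\nu t^{|\nu|}S_{\beta-\nu}(y).
\]
If $\nu_0\in W\varpi_i$ then $B_{\nu_0}\neq0$, so we can solve for the term with $\nu=\nu_0$. The shift by $q^\nu$ turns $v_\xi$ into $v_{\xi+\nu}$. It follows that $\xi$ is good as soon as $\xi-\nu_0+\nu$ is good for all $\nu\in\Pi_i\setminus\{\nu_0\}$.

Fix a $W$-invariant Euclidean norm and a large radius, and choose $\xi_0$ such that all $\xi$ within this radius of $\xi_0$ are good. For any other $\xi$ put $\eta=\xi-\xi_0$. Choose $w$ such that $w^{-1}\eta$ is dominant, and $i$ such that $(w^{-1}\eta,a_i^\vee)\geq c\|\eta\|$, where $c>0$ depends only on the norm. Take $\nu_0=w\varpi_i$. For $\nu\in\Pi_i\setminus\{\nu_0\}$ the vector $\varpi_i-w^{-1}\nu$ lies in $Q_+^\vee$ and has positive inner product with $\varpi_i$, so it involves $a_i^\vee$. Therefore
\[
\|\eta-\nu_0+\nu\|^2\leq\|\eta\|^2-2c\|\eta\|+\|\nu_0-\nu\|^2<\|\eta\|^2,
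\]
provided the radius was large enough. Induction on $\|\eta\|$ finishes the proof.
\end{proof}

\begin{thm}[local limit]\label{local}
In $\mathcal R$ one has $\lim_{\gamma\to\infty}J_\gamma=C\,\Gamma_1$, where
\[
C=\prod_{h_a=1}\frac{(qt;q)_\infty}{(q;q)_\infty}\prod_{h_a>1}\frac{(qt^{h_a};q)_\infty}{(t^{h_a-1};q)_\infty}.
\]
\end{thm}

\begin{proof}
By Eq.~\eqref{E}, the coefficients of $U(x)=E(x)\prod_i(1-x^{a_i^\vee})$ tend to zero, and $U(1)=C$. By Lemma~\ref{growth} the coefficients of $US$ tend to zero as well. Hence $J_\gamma=\sum_{\beta\leq\gamma}(US)_\beta$ tends to $C\sum_\beta S_\beta$.

As a power series in $y$, the sum $\sum_\beta S_\beta$ has constant term $1$ and solves Eq.~\eqref{gen} at $X=t^\rho$. So does $\Gamma_1$. Indeed, by Eq.~\eqref{BS} this amounts to $\sum_\nu\tau(A_{f,\nu})=f(t^\rho)$, which is Eq.~\eqref{eig} for $\lambda=0$. The two series are equal by Lemma~\ref{formal}.
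\end{proof}

\begin{thm}[Macdonald polynomials]\label{main}
Let $G$ be any simple, simply connected group and let $\lambda\in P$. The coefficient of each monomial $q^nt^p$ in $\chi_\alpha(\lambda)$ becomes constant as $\alpha\to\infty$. The limit is zero if $\lambda$ is not dominant. If $\lambda$ is dominant, then
\begin{equation}\label{maineq}
\lim_{\alpha\to\infty}\chi_\alpha(\lambda)=H_0\prod_{a>0}\frac{(t^{h_a};q)_{\lambda_a}}{(qt^{h_a-1};q)_{\lambda_a}}\;P_\lambda ,
\end{equation}
where
\[
H_0=\prod_{a>0}\frac1{1-t^{h_a}}\prod_{h_a>1}\frac1{1-t^{h_a-1}} .
\]
\end{thm}

\begin{proof}
Take $k>\max_i|\lambda_{a_i}|$. By Lemma~\ref{growth} the series $\check J(q^\lambda)=\sum_\beta q^{\langle\beta,\lambda\rangle}\check J_\beta$ converges in $\mathcal R$. Multiply Eq.~\eqref{fix} by $\Delta$, which clears the denominator of $\Gamma_0$. Since $v(J_\gamma)\geq0$ and $\Delta\Gamma_0\Gamma_1=\Delta_+$, Theorem~\ref{local} gives
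\[
\Delta\,\chi_\alpha(\lambda)\longrightarrow C\sum_{w\in W}w\psi,\qquad \psi=e^\lambda\Delta_+\check J(q^\lambda).
\]
As $v(\Delta)=0$, the $\chi_\alpha(\lambda)$ converge to a $W$-invariant element $H\in\mathcal R$, and for every dominant $\mu$
\begin{equation}\label{pair}
\langle H,P_\mu\rangle=C\,\CT(\psi\overline{P_\mu}).
\end{equation}

Regard $\psi$ as $e^\lambda$ times a power series in the $e^{a_i}$. By Eq.~\eqref{At}, the equation \eqref{diffeq} at $x=q^\lambda$ says that
\[
\sum_\nu T_\nu(A_{\bar f,-\nu}\,\psi)=f(q^\lambda t^\rho)\,\psi .
\]
The constant term of such series is invariant under $T_\nu$. Using Eqs.~\eqref{eig} and \eqref{sym} we find
\[
f(q^\lambda t^\rho)\CT(\psi\overline{P_\mu})=\CT(\psi\,D_{\bar f}\overline{P_\mu})=f(q^\mu t^\rho)\CT(\psi\overline{P_\mu}).
\]
Since $\rho$ is regular, the points $q^\lambda t^\rho$ and $q^\mu t^\rho$ are $W$-conjugate only if $\lambda=\mu$. So $\langle H,P_\mu\rangle=0$ for all dominant $\mu\neq\lambda$. An invariant element of $\mathcal R$ orthogonal to every $P_\mu$ is zero, because its product with $\Delta$ is zero. This settles the case in which $\lambda$ is not dominant.

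For dominant $\lambda$ we have $\CT(\psi\overline{P_\lambda})=E'(q^\lambda)$. Eqs.~\eqref{pair} and \eqref{norm} then give
\[
H=\frac{C\,E'(q^\lambda)}{\langle P_\lambda,P_\lambda\rangle}\,P_\lambda
=C\prod_{a>0}\frac{(q^{\lambda_a+1}t^{h_a-1};q)_\infty}{(q^{\lambda_a}t^{h_a};q)_\infty}\,P_\lambda .
\]
This is Eq.~\eqref{maineq}, since $C\prod_{a>0}(qt^{h_a-1};q)_\infty/(t^{h_a};q)_\infty=H_0$.
\end{proof}

\section{Proof of the difference equations}\label{sec6}

We show that the functions $\Gamma\check J_\beta$ satisfy residue conditions that are preserved by the operators $D_f$. The difference of the two sides of Eq.~\eqref{diffeq} then satisfies them too, and it will vanish by induction on the degree. Nothing from Sections~\ref{sec4} and \ref{sec5} is used.

We work with meromorphic functions on $\{0<|q|<1\}\times\{t\neq0\}\times T$. The elements $u=wT_\beta$ of $W\ltimes Q^\vee$ act on them. For an irreducible hypersurface $\Sigma$, call $u$ and $u'$ {\em $\Sigma$-equivalent} if $ue^\lambda=u'e^\lambda$ on $\Sigma$ for all $\lambda\in P$. If $\Sigma$ is a component of $\{e^a=q^n\}$, each class has two elements, and the partner of $T_\beta$ is $s_aT_{\beta+na^\vee}$. For all other $\Sigma$ the classes are singletons.

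A formal sum $\sum_uF_uu$ with meromorphic coefficients is called {\em regular} if, for every $\Sigma$, every class $O$ and every $\lambda$, the function $\sum_{u\in O}F_u\,ue^\lambda$ has no pole along $\Sigma$. For a class $\{u,u'\}$ there is a $\lambda$ such that $ue^\lambda-u'e^\lambda$ has a simple zero along $\Sigma$, because coroots are primitive in $Q^\vee$. So the condition says that $F_u$ and $F_{u'}$ have at most simple poles and that $F_u+F_{u'}$ has none. These are the conditions of Ref.~\cite{GKV}.

\begin{lem}\label{regular}
A finite sum that maps every $e^\lambda$ to a holomorphic function is regular. The product of two regular sums, one of which is finite, is regular.
\end{lem}

\begin{proof}
Let $\cO_\Sigma$ be the valuation ring of $\Sigma$. Each $u$ defines an $\cO_\Sigma$-linear homomorphism from the group ring $\cO_\Sigma[P]$ to $\cO_\Sigma$, sending $\lambda$ to $ue^\lambda$. Inequivalent elements give distinct maximal ideals of the group ring. By the Chinese remainder theorem, some element of the group ring is sent to $1$ by the members of a given class and to $0$ by the other $u$ in the sum, modulo any prescribed power of the maximal ideal. Applying the hypothesis to its multiples isolates that class.

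For the second statement, note that the members of a class $O$ induce the same map from $\Sigma$ onto some hypersurface $\Sigma'$. The identity
\[
F_u\,ug+F_{u'}\,u'g=(F_u+F_{u'})\,ug+F_{u'}(u'g-ug)
\]
shows that a sum is regular precisely when each part $\sum_{u\in O}F_uu$ maps $\cO_{\Sigma'}$ into $\cO_\Sigma$. The part of a product that belongs to one class is a finite sum of compositions of such parts.
\end{proof}

\begin{lem}\label{line}
For $a>0$ and $n\geq1$, the function $J_{na^\vee}-\Gamma_1/s_a\Gamma_1$ has no pole along $\{e^a=q^n\}$.
\end{lem}

\begin{proof}
Let $g\in\bT$ be a very general point of a component of this hypersurface. Since $a$ is primitive in $Q$, a character $q^le^{-\mu}$ with $\mu\in Q$ equals $1$ at $g$ only if it is a power of $q^ne^{-a}$. So a point of $Z^{na^\vee}$ fixed by $g$ has $\langle\phi_i,v_i\rangle=1$ for all $i$. It is therefore a polynomial map to the big cell $N$, and exponential coordinates show that $\phi_i=\exp(zs^n\mathsf e_a)v_i^*$, where $\mathsf e_a$ is a root vector and $z\in\C$. Thus the fixed locus is a line, whose coordinate $z$ has character $q^ne^{-a}$. For $z\neq0$ we get a map $\phi$ without defect, which is a smooth point of $Z^{na^\vee}$.

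By the localization theorem \cite{Th}, the class $\sum_p(-t)^p[\IO^p]$, localized at $g$, is a multiple of the structure sheaf of this line. Hence $J_{na^\vee}=b/(1-q^ne^{-a})$ with $b$ regular at $g$. Restricting the class to the smooth point $\phi$ gives
\[
b(g)=(1-t)\prod_{\theta\neq1}\frac{1-t\theta}{1-\theta},
\]
where $\theta$ runs over the eigenvalues of $g$ on the cotangent space at $\phi$.

The tangent space consists of the sections of $\phi^*T\cB$ that vanish at $s=0$. There is no $H^1$, since $T\cB$ is globally generated. The Lefschetz formula on $\PP^1$ therefore gives the character of the cotangent space as
\[
\sum_{a'>0}\Bigl(\frac{qe^{-a'}}{1-q}+\frac{e^{-s_aa'}}{1-q^{-1}}\Bigr)=\sum_{a'>0}\sum_{l\geq1}\bigl(q^le^{-a'}-q^le^{-s_aa'}\bigr).
\]
So $b(g)$ is also the value at $g$ of $(1-q^ne^{-a})\,\Gamma_1/s_a\Gamma_1$.
\end{proof}

\begin{lem}\label{Freg}
The sum $\mathbf F=\sum_{w,\beta}w\circ\Gamma\check J_\beta\circ T_\beta$ is regular.
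\end{lem}

\begin{proof}
By Eq.~\eqref{fix} and Lemma~\ref{regular}, the finite sum
\[
\mathbf F_\alpha=\sum_{w,\beta}w\circ\Gamma_0J_{\alpha-\beta}\check J_\beta\circ T_\beta
\]
is regular for every $\alpha$. In $\mathbf F_\beta$ the coefficient of $T_\beta$ is $\Gamma_0\check J_\beta$, and that of $s_aT_{\beta+na^\vee}$ is zero for $a>0$, $n>0$. So $\Gamma_0\check J_\beta$ has at most simple poles, and only along $\{e^a=q^{-n}\}$ with $a>0$, $n\geq0$. In particular, the condition on $\mathbf F$ holds for all classes with one element.

Since $w\mathbf F=\mathbf F$, it remains to treat the class $\{T_\beta,s_aT_{\beta'}\}$ along $\{e^a=q^{-n}\}$, where $a>0$, $n\geq0$ and $\beta'=\beta-na^\vee$. For $n=0$ we are adding to a function with a simple pole along $\{e^a=1\}$ its image under $s_a$, and the pole cancels. For $n>0$ the regularity of $\mathbf F_\beta$ says that
\[
\Gamma_0\check J_\beta+s_a(J_{na^\vee})\,s_a(\Gamma_0\check J_{\beta'})
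\]
has no pole. Multiply this by $\Gamma_1$, which is a unit along our hypersurface. The factor $s_a(\Gamma_0\check J_{\beta'})$ has no pole there by the first paragraph. By Lemma~\ref{line} we may therefore replace $\Gamma_1\,s_a(J_{na^\vee})$ by $s_a\Gamma_1$. So $\Gamma\check J_\beta+s_a(\Gamma\check J_{\beta'})$ has no pole, and both terms have at most simple poles.
\end{proof}

We can now prove Theorem~\ref{diff}. The operator $D_f\circ|W|^{-1}\sum_ww$ maps every $e^\lambda$ to a Laurent polynomial, so it is regular. Its product with $\mathbf F$ is $D_f\mathbf F$. By Lemmas~\ref{regular} and \ref{Freg}, the sum
\[
D_f\mathbf F-\mathbf F\sum_\nu f_\nu t^{|\nu|}T_\nu=\sum_{w,\beta}w\circ\Gamma g_\beta\circ T_\beta
\]
is regular, where
\[
g_\beta=\sum_\nu\bigl(\tilde A_\nu\,T_\nu\check J_{\beta-\nu}-f_\nu t^{|\nu|}\check J_{\beta-\nu}\bigr).
\]
Eq.~\eqref{diffeq} states that all $g_\beta$ vanish. By Lemmas~\ref{coef} and \ref{Jprop}, the denominator of $g_\beta$ is a product of factors $1-q^ne^\mu$. By the same lemmas, $g_\beta$ can be expanded as a power series in the $e^{-a_i}$ and as a power series in the $e^{a_i}$, with constant term zero in both cases.

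Suppose that $g_\beta\neq0$, with $|\beta|$ minimal. Let $a>0$. Along $\{e^a=q^n\}$ with $n\geq0$, the function $\Gamma g_\beta$ has at most a simple pole and $\Gamma$ has a simple pole, so $g_\beta$ has none. Along $\{e^a=q^{-n}\}$ with $n>0$, the partner of $T_\beta$ has coefficient $s_a(\Gamma g_{\beta-na^\vee})=0$. So $\Gamma g_\beta$ has no pole there, and $\Gamma$ is a unit. Along any other component of a divisor $\{q^ne^\mu=1\}$, the class of $T_\beta$ is a singleton and $\Gamma$ is again a unit.

Thus $g_\beta$ is a Laurent polynomial in the $e^\mu$. By the two expansions, its exponents are nonzero and lie both in $-Q_+$ and in $Q_+$. Hence $g_\beta=0$, and this contradiction proves Theorem~\ref{diff}. \qed

\section{Concluding remarks}\label{sec7}

\subsection{Perversity}
In type $A$ the dimensions of the fibres of the Laumon resolution bound the cohomology sheaves of $\IO^p$. The same bound holds without a small resolution.

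\begin{thm}[support conditions]\label{perv}
At a quasimap whose defect has total degree $\beta$ and occupies $l$ points, the sheaf $\mathcal H^k(\IO^p)$ vanishes for $k>|\beta|-l$.
\end{thm}

\begin{proof}
After translation by $G$ we may assume that the underlying map sends the points of the defect into the big cell. By factorization, $\cQ^\alpha$ is then \'etale locally the product of a smooth variety and $l$ zastava spaces near their origins. By the K\"unneth formula it suffices to show that $H^k(Z^\beta,\IO^p)=0$ for $k\geq|\beta|>0$. We use induction on $|\beta|$.

Take $\sigma=-2\rho^\vee$. In weight zero the claim follows from Eq.~\eqref{wzero}. By Lemma~\ref{weights}, there are no negative weights, and the part of positive weight injects into $H^k(Z',\IO^p)$, where $Z'=Z^\beta\setminus\iota(\A^\beta)$. On $Z'$ the defect has degree smaller than $\beta$. By induction, $\mathcal H^j(\IO^p)$ is supported there on quasimaps whose defect has degree $\gamma$ with $|\gamma|\geq j$. This support meets each fibre of $\pi$ in dimension at most $|\beta|-j$.

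The map $Z'\to Z'/\sigma$ is affine, and $Z'/\sigma$ is projective over the affine variety $\A^\beta$. The image of the support has fibres of dimension at most $|\beta|-j-1$ over $\A^\beta$. Hence $H^i(Z',\mathcal H^j(\IO^p))=0$ for $i+j\geq|\beta|$, as required.
\end{proof}

Consider the quasimaps with defect $\beta\neq0$ at a given point of $\PP^1$. They form a subvariety of codimension $2|\beta|$. At its generic point the stalk of $\IO^p$ lies in degrees below $|\beta|$. By (b) and local duality, the local cohomology there lies in degrees above $|\beta|$. These are the strict inequalities that define minimal extensions for the middle perversity \cite{AB}.

\subsection{The scheme of formal arcs}\label{arcs}
The conjecture of Ref.~\cite{BFS} replaces the family $\cQ^\alpha$ by one scheme of infinite type, in which the polynomials $\phi_i$ become power series. It concerns the minimal extensions of the sheaves of forms from the open orbit of that scheme. We have not constructed sheaves on this scheme, and we do not compare those extensions with our complexes. Theorem~\ref{main} gives the Macdonald polynomial formula for every $G$ as a limit over the spaces $\cQ^\alpha$, and Theorem~\ref{perv} gives the perversity on these spaces.

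\subsection{Other families}
For root systems with two root lengths, the ordinary quasimap spaces produce the polynomials with the same $q$ and $t$ for all roots, and Theorem~\ref{dthm} exchanges $B_n$ and $C_n$. The families in which $q$ depends on the root length, those with unequal parameters, and the Koornwinder-Macdonald polynomials of Ref.~\cite{vD} are not treated here.

\begin{thebibliography}{99}

\bibitem{AB} D. Arinkin and R. Bezrukavnikov, {\em Perverse coherent sheaves}, Mosc. Math. J. {\bf 10} (2010), 3--29.

\bibitem{BFQ} P. Baum, W. Fulton, and G. Quart, {\em Lefschetz-Riemann-Roch and coherent sheaves on singular varieties}, Acta Math. {\bf 143} (1979), 193--211.

\bibitem{BF} A. Braverman and M. Finkelberg, {\em Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. {\bf 27} (2014), 1147--1168.

\bibitem{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory, and I. Mirkovi\'c, {\em Intersection cohomology of Drinfeld's compactifications}, Selecta Math. {\bf 8} (2002), 381--418; erratum, {\bf 10} (2004), 429--430.

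\bibitem{BFS} A. Braverman, M. Finkelberg, and J. Shiraishi, {\em Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, Contemp. Math. {\bf 610} (2014), 23--41.

\bibitem{Cha} O. Chalykh, {\em Macdonald polynomials and algebraic integrability}, Adv. Math. {\bf 166} (2002), 193--259.

\bibitem{Ch1} I. Cherednik, {\em Double affine Hecke algebras and Macdonald's conjectures}, Ann. of Math. {\bf 141} (1995), 191--216.

\bibitem{Ch2} I. Cherednik, {\em Macdonald's evaluation conjectures and difference Fourier transform}, Invent. Math. {\bf 122} (1995), 119--145.

\bibitem{vD} J. F. van Diejen, {\em Self-dual Koornwinder-Macdonald polynomials}, Invent. Math. {\bf 126} (1996), 319--339.

\bibitem{FFKM} B. Feigin, M. Finkelberg, A. Kuznetsov, and I. Mirkovi\'c, {\em Semi-infinite flags II}, Amer. Math. Soc. Transl. Ser. 2 {\bf 194} (1999), 113--148.

\bibitem{FM} M. Finkelberg and I. Mirkovi\'c, {\em Semi-infinite flags I}, Amer. Math. Soc. Transl. Ser. 2 {\bf 194} (1999), 81--112.

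\bibitem{GKV} V. Ginzburg, M. Kapranov, and E. Vasserot, {\em Residue construction of Hecke algebras}, Adv. Math. {\bf 128} (1997), 1--19.

\bibitem{Gi} A. Givental, {\em Equivariant Gromov-Witten invariants}, Internat. Math. Res. Notices (1996), no.~13, 613--663.

\bibitem{GL} A. Givental and Y.-P. Lee, {\em Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. {\bf 151} (2003), 193--219.

\bibitem{KS} S. Kebekus and C. Schnell, {\em Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. {\bf 34} (2021), 315--368.

\bibitem{Ku} A. Kuznetsov, {\em Laumon's resolution of Drinfeld's compactification is small}, Math. Res. Lett. {\bf 4} (1997), 349--364.

\bibitem{Ma1} I. G. Macdonald, {\em Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

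\bibitem{Ma2} I. G. Macdonald, {\em Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

\bibitem{Ne} A. Negu\c{t}, {\em Laumon spaces and the Calogero-Sutherland integrable system}, Invent. Math. {\bf 178} (2009), 299--331.

\bibitem{NS} M. Noumi and J. Shiraishi, {\em A direct approach to the bispectral problem for the Ruijsenaars-Macdonald $q$-difference operators}, preprint, 2012.

\bibitem{Sa1} M. Saito, {\em Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. {\bf 24} (1988), 849--995.

\bibitem{Sa2} M. Saito, {\em Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. {\bf 26} (1990), 221--333.

\bibitem{Sh} J. Shiraishi, {\em Affine screening operators, affine Laumon spaces, and conjectures concerning non-stationary Ruijsenaars functions}, arXiv:1903.07495.

\bibitem{St} J. V. Stokman, {\em Connection coefficients for basic Harish-Chandra series}, Adv. Math. {\bf 250} (2014), 351--386.

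\bibitem{Te} C. Teleman, {\em The quantization conjecture revisited}, Ann. of Math. {\bf 152} (2000), 1--43.

\bibitem{Th} R. W. Thomason, {\em Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. {\bf 68} (1992), 447--462.

\end{thebibliography}

\end{document}
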